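\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\setlist[enumerate]{label=(\roman*),itemsep=4pt}
\numberwithin{equation}{section}
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Setup}[Lemma]{Setup}
\newtheorem{ThmIntro}{Theorem}
\renewcommand{\theThmIntro}{\Alph{ThmIntro}}
\def\BR{\mathbb{R}}
\def\BT{\mathbb{T}}
\def\Rpos{\BR_{>0}}
\def\fa{\mathfrak{a}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\Sp{\operatorname{Sp}(2n,\BR)}
\def\PSp{\operatorname{PSp}(2n,\BR)}

\begin{document}
\setlength{\parindent}{0pt}
\setlength{\parskip}{7pt}

\title[Friezes, crossings, and maximal representations]{Friezes, crossings, and the boundary of the space of maximal representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A maximal representation of a closed surface group in $\Sp$ determines a geodesic current. For $n=1$, the currents which arise when representations degenerate are Thurston's measured laminations.

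\medskip\noindent
We identify these limit currents for every $n$: a current occurs if and only if its support contains no $n+1$ pairwise crossing geodesics. Each of them is already a limit of Hitchin representations.

\medskip\noindent
The proof uses a $T$-path formula to turn a current into a tropical frieze, and then lifts the frieze to the positive real numbers by gluing.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

This paper determines the boundary, in the space of geodesic currents, of the space of maximal representations of a closed surface group in $\Sp$, and of its Hitchin component. See Definition \ref{def:limit} and Theorem \ref{thm:A}.

For $n=1$ the boundary is Thurston's space of measured laminations, in the form given by Bonahon \cite{B}. Finding its counterpart in higher rank is a basic problem of higher Teichm\"uller theory; see \cite{W} for a survey. Parreau \cite{Pa} constructed a compactification by length functions. Martone and Zhang \cite{MZ} attached currents to maximal representations, and Burger, Iozzi, Parreau, and Pozzetti \cite{BIPP1,BIPP2} studied the currents at the boundary.

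For $n=2$, Ouyang and Tamburelli \cite{OT} described a related compactification of the Hitchin component by flat metrics and laminations. Reid \cite{R} found restrictions on the self-intersections of boundary currents for $\operatorname{SL}(n,\BR)$, using a different, oriented current. Fock and Goncharov \cite{FG} and Le \cite{Le} treated the boundary through tropical points and affine buildings. To our knowledge, the set of currents which actually occur has not been identified for general $n$.

Our method has a parallel in the work of \c{C}anak\c{c}\i{} and J\o rgensen \cite{CJ}. They glue friezes along diagonals and expand them as sums over $T$-paths without ever subtracting, so the same constructions work over $\Rpos$ and over the tropical semifield. We work with friezes of symplectic flags, where the required positivity and gluing are due to Lusztig \cite{Lu} and Fock and Goncharov \cite{FG}.

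\subsection{Limit currents}~\\
\vspace{-3.4ex}

Throughout, $S$ is a closed oriented hyperbolic surface, $\Gamma=\pi_1(S)$, and $n\geqslant1$. A \emph{geodesic} is an unordered pair of distinct points of the circle $\partial\Gamma$. A \emph{current} is a $\Gamma$-invariant Radon measure on the space of geodesics. If $a,b,c,d$ are distinct and cyclically ordered, then the \emph{box} $[a,b]\times[c,d]$ consists of the geodesics with one end in each interval. An \emph{$r$-crossing} is a set of $r$ pairwise crossing geodesics.

A maximal representation $\rho:\Gamma\to\Sp$ has a continuous equivariant map from $\partial\Gamma$ to the space of Lagrangians \cite{BILW}. After removing any one point of $\partial\Gamma$ and choosing suitable coordinates, these Lagrangians are the graphs of symmetric matrices $X(a)$, with $X(b)-X(a)$ positive definite for $a<b$. By \cite{MZ} there is a current $\mu_\rho$ such that, for $a<b<c<d$,
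\begin{equation}
\label{equ:current}
\mu_\rho\big([a,b]\times[c,d]\big)=\log\frac{\det\big(X(c)-X(a)\big)\det\big(X(d)-X(b)\big)}{\det\big(X(d)-X(a)\big)\det\big(X(c)-X(b)\big)}.
\end{equation}
A \emph{Hitchin representation} is a deformation of a \emph{principal Fuchsian} one, that is, of a Fuchsian representation composed with the irreducible representation $\operatorname{SL}(2,\BR)\to\Sp$. With compatible orientations, Hitchin representations are maximal \cite{BILW}.

\begin{Definition}[Limit currents]
\label{def:limit}
A non-zero current $\mu$ is a \emph{limit} of representations $\rho_1,\rho_2,\ldots$ if there are positive numbers $\varepsilon_m\to0$ such that $\varepsilon_m\mu_{\rho_m}\to\mu$ in the weak-$*$ topology.
\end{Definition}

The condition $\varepsilon_m\to0$ singles out the degenerating sequences, so the boundary consists of the projective classes of limits. Our main result is the following.

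\begin{ThmIntro}[Limit currents and crossings]
\label{thm:A}
The following are equivalent for a non-zero current $\mu$ on $S$.
\begin{enumerate}
\item $\mu$ is a limit of Hitchin representations in $\Sp$.
\item $\mu$ is a limit of maximal representations in $\Sp$.
\item The support of $\mu$ contains no $(n+1)$-crossing.
\end{enumerate}
\end{ThmIntro}

For example, if $n=1$, then (iii) says that $\mu$ is a measured lamination. A closed geodesic on $S$ whose lifts contain an $r$-crossing, but no larger one, is a limit precisely when $n\geqslant r$.

\subsection{Gluing}~\\
\vspace{-3.4ex}

Section \ref{sec:definitions} defines friezes of rank $n$. A frieze over $\Rpos$ is a positive configuration of symplectic flags, and a frieze over $\BT=(\BR,\max,+)$ is called tropical. A frieze $\xi$ has cross-ratios $[a,b;c,d]_\xi$, which over $\Rpos$ are given by the right hand side of \eqref{equ:current}. The representations in Theorem \ref{thm:A} are supplied by our second result.

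\begin{ThmIntro}[Lifting tropical friezes]
\label{thm:B}
Let $Z\subseteq\partial\Gamma$ be a dense $\Gamma$-invariant set of points with trivial stabiliser, and let $\xi$ be a $\Gamma$-invariant tropical frieze on $Z$. Suppose that $\mu$ is a current with $\mu([a,b]\times[c,d])=[a,b;c,d]_\xi$ for every box with corners in $Z$.

Then there are Hitchin representations $\rho_t$ with $t^{-1}\mu_{\rho_t}\to\mu$ as $t\to\infty$.
\end{ThmIntro}

Our third result gives the restriction on crossings in a uniform form.

\begin{ThmIntro}[Crossing boxes]
\label{thm:C}
Let $\rho$ be maximal, and let $p_0,\ldots,p_{n+1},q_0,\ldots,q_{n+1}$ be distinct and cyclically ordered. There is $l\in\{1,\ldots,n+1\}$ such that
\[
\mu_\rho\big([p_{l-1},p_l]\times[q_{l-1},q_l]\big)\leqslant n\log\big(6(n+1)^2+4\big).
\]
\end{ThmIntro}

\subsection{Length functions}~\\
\vspace{-3.4ex}

Theorem \ref{thm:A} can be restated in terms of lengths. For maximal $\rho$, let $\ell_\rho(\gamma)$ be twice the sum of the logarithms of the $n$ largest moduli of eigenvalues of $\rho(\gamma)$. This is the intersection number $i(\mu_\rho,\gamma)$ by \cite{MZ}. The intersection number is continuous, and currents having bounded intersection with a filling curve form a relatively compact set \cite{B}.

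Hence a non-zero function on $\Gamma$ is a pointwise limit of functions $\varepsilon_m\ell_{\rho_m}$ with $\varepsilon_m\to0$ if and only if it equals $i(\mu,-)$ for a current $\mu$ without $(n+1)$-crossings.

Section \ref{sec:definitions} sets up friezes, and Section \ref{sec:BC} contains the proofs of Theorems \ref{thm:B} and \ref{thm:C}. Section \ref{sec:paths} builds tropical friezes from chord diagrams and finite measures. Theorem \ref{thm:A} is deduced in Section \ref{sec:A}.

\section{Semifields and flags}
\label{sec:definitions}

The semifield $K$ is always $\Rpos$ or $\BT$. A \emph{polygon} is a finite cyclically ordered set with at least three vertices. The letter $L$ denotes constants which depend only on $n$ and on the number of vertices of the polygon in question.

\begin{Setup}[The group]
Let $\fa=\BR^n$, with standard basis $e_1,\ldots,e_n$. For $i<n$ set
\[
\alpha_i(H)=H_i-H_{i+1},\quad \alpha_i^\vee=e_i-e_{i+1},\quad x_i(r)=1+r(E_{i,i+1}+E_{2n-i,2n+1-i}),
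\]
and set $\alpha_n(H)=2H_n$, $\alpha_n^\vee=e_n$, $x_n(r)=1+rE_{n,n+1}$. Let $y_i(r)$ be the transpose of $x_i(r)$, and let
\[
e^H=\operatorname{diag}(e^{H_1},\ldots,e^{H_n},e^{-H_n},\ldots,e^{-H_1}).
\]
These matrices preserve an antidiagonal symplectic form with alternating signs. The functions $\omega_j(H)=H_1+\cdots+H_j$ satisfy $\omega_j(\alpha_i^\vee)=\delta_{ij}$. We call $H$ \emph{dominant} if $\alpha_i(H)\geqslant0$ for each $i$.

A \emph{flag} is a complete flag of isotropic subspaces. The flags $F_\infty$ and $F_0$ are those fixed by the upper and the lower triangular symplectic matrices.
\end{Setup}

Let $(i_1,\ldots,i_N)$ be a reduced word for the longest element of the Weyl group; this element acts on $\fa$ as $-1$. Let $U(\Rpos)$ be the set of products $x_{i_1}(r_1)\cdots x_{i_N}(r_N)$ with all $r_l>0$. We use the following standard facts.
\begin{itemize}
\item The set does not depend on the word, and the $r_l$ are coordinates on it. Changing the word, or multiplying on either side by $x_i(r)$, is given by subtraction-free rational functions \cite{Lu}.
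\item The coordinates are subtraction-free rational functions of minors of the matrix which are positive on $U(\Rpos)$ \cite{BZ}.
\end{itemize}
The formulae in the first item also define a semigroup $U(\BT)$. Conjugation by $e^H$ gives an action $u\mapsto H\cdot u$ of $\fa$. Over $\BT$ it adds $\alpha_i(H)$ to the parameter of each letter $x_i$.

Define $\chi,D:U(\Rpos)\to\fa$ as follows. The number $\alpha_i(\chi(u))$ is the logarithm of the entry $u_{i,i+1}$, which is the sum of the parameters of the letters $x_i$. The number $\omega_j(D(u))$ is the logarithm of the upper right $j\times j$ minor of $u$. Both maps have tropical versions, and
\[
\chi(H\cdot u)=\chi(u)+H,\qquad D(H\cdot u)=D(u)+2H.
\]
The upper right $j\times j$ minor is proportional to $r_1$ if $j=i_1$, and independent of $r_1$ otherwise \cite{BZ}. So over $\BT$,
\begin{equation}
\label{equ:first}
\text{adding $\eta$ to $r_1$ adds $\eta\alpha_{i_1}^\vee$ to $D(u)$.}
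\end{equation}

\begin{Definition}[$T$-paths]
Let $(i_1,\ldots,i_k)$ be any word, and let $I,J\subseteq\{1,\ldots,2n\}$ have the same size. A \emph{$T$-path} from $I$ to $J$ is a sequence $I=I_0,I_1,\ldots,I_k=J$ such that $x_{i_l}(1)$ has a non-zero minor with rows $I_{l-1}$ and columns $I_l$ for each $l$.
\end{Definition}

Write $\Sigma I$ for the sum of the elements of $I$. The Cauchy--Binet formula gives the \emph{$T$-path formula} for minors,
\begin{equation}
\label{equ:Tpath}
\Delta_{I,J}\big(x_{i_1}(r_1)\cdots x_{i_k}(r_k)\big)=\sum_{T\text{-paths}}\ \prod_{l=1}^k r_l^{\Sigma I_l-\Sigma I_{l-1}}.
\end{equation}
The exponents are non-negative, and an exponent is zero exactly when $I_l=I_{l-1}$. Each term has degree $\Sigma J-\Sigma I\leqslant n^2$, however long the word is.

\begin{Definition}[Friezes]
Let $o$ be a vertex of a polygon $P$, so $P\setminus\{o\}$ is linearly ordered. A \emph{frieze} on $P$ over $K$, based at $o$, is a family of elements $u(a,b)\in U(K)$, for $a<b$ in $P\setminus\{o\}$, such that
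\begin{equation}
\label{equ:Ptolemy}
u(a,c)=u(a,b)u(b,c)\quad\text{for }a<b<c.
\end{equation}
Families are identified under the simultaneous action of $\fa$. The \emph{coordinates} of the frieze are those of the $u(a,b)$ with $a,b$ neighbours, modulo $\fa$. Over $\Rpos$ we take their logarithms.
\end{Definition}

For $n=1$, Equation \eqref{equ:Ptolemy} is the Ptolemy relation of \cite{CJ} for the quadrangle $o,a,b,c$, with the values on diagonals through $o$ scaled to $1$.

A real frieze gives flags $F(o)=F_\infty$, $F(a_1)=F_0$, and $F(a)=u(a_1,a)F_0$, where $a_1$ is the successor of $o$. Tuples in the resulting $\PSp$-orbit are called \emph{positive}. By \cite[thm.\ 1.2 and sec.\ 8]{FG}, a positive tuple has trivial stabiliser and determines its frieze, positivity does not depend on $o$, and changing $o$ is given by subtraction-free rational functions.

It follows that friezes over either semifield are independent of the base vertex and can be restricted to subpolygons. Over $\BT$, coordinate changes and restrictions are piecewise linear and positively homogeneous, hence Lipschitz. We measure the distance between tropical friezes by a norm in any one coordinate system. A frieze on an infinite cyclically ordered set is a compatible family of friezes on its finite subpolygons.

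Real friezes $\xi_t$ \emph{tend to} a tropical frieze $\xi$ if their coordinates, divided by $t$, converge to those of $\xi$ as $t\to\infty$. We use the same term for elements of $U(K)$. In logarithmic coordinates a subtraction-free map differs from its tropical version by a bounded amount. So this notion is independent of coordinates and is preserved by restriction. Every tropical frieze arises in this way.

\begin{Definition}[Cross-ratios]
For two flags of a real frieze, let $\langle a,b\rangle_j$ be the determinant of the symplectic pairing between chosen bases of their $j$-dimensional members. For cyclically ordered $a,b,c,d$, define $C(a,b;c,d)\in\fa$ by
\[
\omega_j\big(C(a,b;c,d)\big)=\log\left|\frac{\langle a,c\rangle_j\langle b,d\rangle_j}{\langle a,d\rangle_j\langle b,c\rangle_j}\right|.
\]
Write $D(a,b)=D(b,a)=D(u(a,b))$. If the base vertex is none of the four, then
\begin{equation}
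\label{equ:C}
C(a,b;c,d)=D(a,c)+D(b,d)-D(a,d)-D(b,c).
\end{equation}
If it is $d$, then $C(a,b;c,d)=D(a,c)-D(b,c)$. These formulae define $C$ over $\BT$ as well. We set
\[
[a,b;c,d]_\xi=\omega_n\big(C(a,b;c,d)\big),\qquad m\big([a,b]\times[c,d]\big)=\sum_{j=1}^n\omega_j\big(C(a,b;c,d)\big).
\]
\end{Definition}

\begin{Lemma}
\label{lem:move}
Let $y,a,a',z$ be four consecutive vertices of $P$, and let $\xi$ be a tropical frieze on $P$. Then each $\omega_j(C(a,a';z,y))$ is non-negative. When $a$ is identified with $a'$, the restrictions of $\xi$ to $P\setminus\{a'\}$ and $P\setminus\{a\}$ are at distance at most $L\,m([a,a']\times[z,y])$.
\end{Lemma}

\begin{proof}
Base the frieze at $y$. The two restrictions differ only in their first elements, which are $u(a,a')u(a',z)$ and $u(a',z)$. Pass from the latter to the former by multiplying on the left by one letter at a time.

For a letter $x_i$, use a reduced word which begins with $i$. Only the first coordinate changes, and it increases by some $\eta\geqslant0$. By \eqref{equ:first}, $D$ increases by $\eta\alpha_i^\vee$. The total increase of $D$ is $C(a,a';z,y)$. This proves the first claim and shows that the numbers $\eta$ have sum $m([a,a']\times[z,y])$. The second claim follows because coordinate changes are Lipschitz.
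\end{proof}

The function $C$ is additive when either interval is subdivided. Hence $\omega_j\circ C$ and $m$ are monotone under inclusion of boxes.

The next lemma is the gluing of \cite{FG}; it plays the role of \cite[thm.\ B]{CJ}. Let the internal diagonal $\{x,x'\}$ divide $P$ into $P_1$ and $P_2$. Choose $z_i\in P_i$ with $x,z_1,x',z_2$ distinct and cyclically ordered. With base vertex $x$, define the \emph{gluing parameter}
\[
\sigma=\chi\big(u(x',z_2)\big)-\chi\big(u(z_1,x')\big)\in\fa.
\]

\begin{Lemma}
\label{lem:glue}
\begin{enumerate}
\item Given friezes on $P_1$ and $P_2$ and $\sigma\in\fa$, there is a unique frieze on $P$ with these restrictions and this gluing parameter.
\item Real friezes $\xi_t$ tend to $\xi$ if and only if they do so on $P_1$ and $P_2$ and $\sigma_t/t\to\sigma$.
\item Over $\Rpos$, changing $\sigma$ by $\tau$ while fixing the restrictions also changes the gluing parameter with base vertex $x'$ by $\tau$.
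\end{enumerate}
\end{Lemma}

\begin{proof}
With base vertex $x$, the coordinates fall into one block for each $P_i$. The restrictions determine each block up to its own element of $\fa$, and $\sigma$ determines the difference of these two elements. This proves (i) and (ii).

For (iii), arrange that $F(x)=F_\infty$ and $F(x')=F_0$. The change applies $e^\tau$ to the flags of $P_2$. Moving the base to $x'$ exchanges $F_\infty$ and $F_0$, which replaces $\tau$ by $-\tau$. It also exchanges the order of the two blocks, so the signs cancel.
\end{proof}

Finally, a Hitchin representation $\rho$ has a continuous equivariant map from $\partial\Gamma$ to flags. This map sends cyclically ordered tuples to positive tuples, and sends the attracting point of $\gamma\neq1$ to the attracting flag of $\rho(\gamma)$; see \cite{La} and \cite[thm.\ 1.15]{FG}. Thus $\rho$ gives an invariant real frieze on $\partial\Gamma$, whose cross-ratios are the numbers \eqref{equ:current}. Hitchin representations in $\PSp$ lift to $\Sp$, and we do not distinguish between the two.

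\section{Proofs of Theorems \ref{thm:B} and \ref{thm:C}}
\label{sec:BC}

To prove Theorem \ref{thm:B} we cut $S$ along a closed curve and triangulate the rest, as in \cite{BD} and \cite{FG}. The curve must be chosen so that the tropical frieze is continuous at the ends of its lifts.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Step 1: Choosing the curve. Let the \emph{$j$-weight} of a geodesic be the infimum of $\omega_j\circ C$ over the boxes with corners in $Z$ which contain it in their interior. We will find a non-separating simple closed curve $c$ whose lifts have $j$-weight zero for each $j$.

Suppose that there is an $r$-crossing of geodesics of positive $j$-weight. Choose cyclically ordered $p_0,\ldots,p_r,q_0,\ldots,q_r\in Z$ such that the $l$th geodesic is interior to $[p_{l-1},p_l]\times[q_{l-1},q_l]$. The numbers $c_{lk}=\omega_j(C(p_{l-1},p_l;q_{k-1},q_k))$ are non-negative, and $c_{ll}>0$.

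Take real friezes on these points which tend to $\xi$, and expand the determinant of the matrix $(\langle p_l,q_k\rangle_j)_{0\leqslant l,k\leqslant r}$. The diagonal term divided by the term of a permutation $w$ has modulus $\exp(t\sum N_{lk}c_{lk}+o(t))$, where
\[
N_{lk}=\min(l,k)-\#\{\,i<l\mid w(i)<k\,\}\geqslant0.
\]
If $w\neq1$, then some $N_{ll}$ is positive. So the determinant is non-zero for large $t$. The entries are pairings of vectors in $\bigwedge^j\BR^{2n}$, whence $r<\binom{2n}{j}$.

Now take simple closed curves $c_0$ and $d$ which meet once, and let $c_k$ be the image of $c_0$ under $k$ Dehn twists along $d$. Let $\delta\in\Gamma$ represent $d$. After inverting $\delta$ if necessary, $c_k$ has a lift $\{a_k,\delta^kb_k\}$, where $a_k$ and $b_k$ stay in compact subsets of the two open intervals bounded by the fixed points of $\delta$.

Translate this lift by $\delta^{-\lfloor k/2\rfloor}$. Its ends then tend to the two fixed points of $\delta$, from opposite sides of the axis. So every infinite set of these lifts contains arbitrarily large crossings. Hence only finitely many $c_k$ have a positive weight, and we let $c$ be one of the others.

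Step 2: Extending the frieze. Orient $c$, and let $V$ be the set of end points of its lifts. This is a dense invariant set. For a lift, write $\gamma$ for the positive generator of its stabiliser, and $c^+$, $c^-$ for the attracting and repelling points.

Let $J$ be a closed interval with ends in $Z$ and $c^+\notin J$. Let $p(J)$ be the limit of $m(I\times J)$ as the interval $I$ shrinks to $c^+$. The function $p$ is monotone and $\gamma$-invariant. By Step 1 it tends to zero as $J$ shrinks to $c^-$. Negative powers of $\gamma$ move any $J$ into any neighbourhood of $c^-$, so $p=0$. The same argument applies at $c^-$.

Given a finite subset of $Z\cup V$, replace its points in $V$ by nearby points of $Z$. Since $p=0$, Lemma \ref{lem:move} shows that the resulting friezes converge as the replacements approach the original points. This extends $\xi$ to an invariant frieze on $Z\cup V$. By the same estimate, the extension is continuous when a vertex tends to a point of $V$.

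Approximating a box with corners in $V$ from inside and from outside shows that its boundary is $\mu$-null and that its measure is its cross-ratio.

Base $\xi$ at $c^+$. By invariance there is $H\in\fa$ such that
\[
u(\gamma y,\gamma y')=H\cdot u(y,y')\quad\text{for all }y<y',
\]
and $H$ is the same for each lift. If $y>c^-$, then $\gamma y>y$, so $H\cdot u(c^-,y)=u(c^-,y)u(y,\gamma y)$. Applying $\chi$ shows that $H$ is dominant. Define $H_0\in\fa$ by $\alpha_i(H_0)=1$ for each $i$, and set $H_t=tH+H_0$.

Step 3: Gluing triangles. The lifts of $c$ cut the universal cover into \emph{regions}. For a region $R$, let $\Gamma_R$ be its stabiliser. Let $V(R)$ be the set of end points of the lifts which bound it, and $V^+(R)$ the subset of attracting points.

Regard $S\setminus c$ as a surface of positive genus with two punctures, and choose an ideal triangulation containing a loop at each puncture. It lifts to a $\Gamma_R$-invariant triangulation with vertex set $V^+(R)$, and $\Gamma_R$ acts freely on the triangles and edges.

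For each orbit of triangles choose real friezes which tend to $\xi$. For each orbit of edges choose as gluing parameter $t$ times that of $\xi$. By Lemma \ref{lem:glue} these data give $\Gamma_R$-invariant real friezes $\xi_t$ on $V^+(R)$ which tend to $\xi$. Positive triples have trivial stabiliser, so the flags are equivariant for a representation $\rho'_t:\Gamma_R\to\PSp$.

Base $\xi_t$ at $c^+\in V^+(R)$. The element $\rho'_t(\gamma)$ is upper triangular and preserves positivity, so its diagonal part is $e^{H'}$ for some $H'\in\fa$. It satisfies $u_t(\gamma y,\gamma y')=H'\cdot u_t(y,y')$. Applying $\chi$ shows that $H'/t\to H$. It also shows that, up to sign, $H'$ is the sum of the gluing parameters of the edges at $c^+$ in one period.

By Lemma \ref{lem:glue}(iii), changing the parameter of one of the two loops by $\tau$ changes $H'$ by $\pm2\tau$ at its own puncture, and does not change $H'$ at the other. After changes of size $o(t)$, we can therefore assume that $H'=H_t$ at both punctures.

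Step 4: Gluing along the curve. Since each $\alpha_i(H_t)\geqslant1$, both boundary holonomies are conjugate to $e^{H_t}$, and the flag at each $c^+$ is attracting. The group $\Gamma$ is an HNN extension of $\Gamma_R$, so a choice of conjugating element extends $\rho'_t$ to a representation $\rho_t$ of $\Gamma$.

We can take $\rho_t$ to be Hitchin. Indeed, consider all data as in Step 3 for which the two elements $H'$ agree and satisfy $\alpha_i(H')>0$ for each $i$. They form a path connected space, because the triangles, the parameters of all edges except the two loops, and $H'$ can be chosen independently. This space contains the data of a principal Fuchsian representation. Along a path from those data to ours, the conjugating element can be chosen continuously.

The frieze of $\rho_t$ agrees with $\xi_t$ on $V^+(R)$, since both consist of attracting flags. We denote it by $\xi_t$ too.

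Let $R'$ be the region adjacent to $R$ along $\{c^+,c^-\}$, and fix reference points in $V^+(R)$ and $V^+(R')$ different from $c^+$. We may multiply the conjugating element by any element of the identity component of the centraliser of $\rho_t(\gamma)$. The representation remains Hitchin, and the gluing parameter along $\{c^+,c^-\}$ changes by an arbitrary element of $\fa$. We make this parameter equal to $t$ times that of $\xi$.

Step 5: The repelling points. We claim that $\xi_t$ tends to $\xi$ on $V^+(R)\cup\{c^-\}$ for each lift bounding $R$. Use the base vertex $c^+$, and choose representatives such that $u_t(y,y')$ tends to $u(y,y')$ for $y,y'\in V^+(R)\setminus\{c^+\}$. Assume that these points come after $c^-$; the other case is symmetric. It is enough to show that $u_t(c^-,y)$ tends to $u(c^-,y)$.

Put $w_l=(-lH_t)\cdot u_t(\gamma^{-1}y,y)$. Then
\[
u_t(\gamma^{-k}y,y)=w_{k-1}\cdots w_1w_0,
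\]
and this converges to $u_t(c^-,y)$ as $k\to\infty$ because the flag map is continuous. Set $M=n^2$, and expand a minor $\Delta$ by the $T$-path formula \eqref{equ:Tpath}. Each term uses letters from blocks $w_{l_1},\ldots,w_{l_p}$, where $l_1>\cdots>l_p\geqslant0$ and $p\leqslant M$.

Replacing these blocks by $w_{p-1},\ldots,w_0$ gives a term of $\Delta(w_{M-1}\cdots w_0)$. Since $\alpha_i(H_t)\geqslant1$, the original term is at most $\prod_se^{-(l_s-p+s)}$ times the new one. Summing over the indices $l_s$ gives
\[
\Delta\big(u_t(\gamma^{-k}y,y)\big)\leqslant\Delta\big(u_t(c^-,y)\big)\leqslant2^M\Delta\big(u_t(\gamma^{-k}y,y)\big)\quad\text{for }k\geqslant M.
\]
Coordinates are subtraction-free functions of minors, so $u_t(c^-,y)$ tends to $u(\gamma^{-k}y,y)$ for every $k\geqslant M$. This element is therefore independent of $k$, and it equals $u(c^-,y)$ by the continuity in Step 2.

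Step 6: Convergence. We first show that $\xi_t$ tends to $\xi$ on each finite $P\subset V(R)$, by induction on the number of repelling points in $P$. If $c^-\in P$, enlarge $P$ by points of $V^+(R)$ so that it has an ear $\{c^+,c^-,y\}$ with $y\in V^+(R)$, and a further point $y'\in V^+(R)$. Step 5 applies to $\{c^+,c^-,y,y'\}$ and induction applies to $P\setminus\{c^-\}$. Lemma \ref{lem:glue}(ii) gives the claim for $P$.

By invariance this holds for every region. A finite subset of $V$ lies in the union of the sets $V(R)$ over a finite connected family of regions. Gluing these one at a time, using Step 4 and Lemma \ref{lem:glue}(ii), shows that $\xi_t$ tends to $\xi$ on $V$.

Hence $t^{-1}\mu_{\rho_t}$ converges to $\mu$ on each box with corners in $V$. These boxes have null boundaries and $V$ is dense, so $t^{-1}\mu_{\rho_t}\to\mu$ in the weak-$*$ topology.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
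Regard positive definite matrices as quadratic forms. Their parallel sum $A:B=(A^{-1}+B^{-1})^{-1}$ satisfies
\[
(A:B)(v)=\min_{v=v_1+v_2}\big(A(v_1)+B(v_2)\big),\qquad \det A\det B=\det(A:B)\det(A+B).
\]
In particular, $A:B\leqslant A$ and $A:B\leqslant B$.

Remove a point between $q_{n+1}$ and $p_0$, and choose $z$ between $p_{n+1}$ and $q_0$. For $1\leqslant l\leqslant n+1$ set
\begin{align*}
A_l&=X(z)-X(p_{l-1}), & E_l&=X(z)-X(p_l),\\
B_l&=X(q_l)-X(z), & E'_l&=X(q_{l-1})-X(z).
\end{align*}
Put $M_l=E_l+E'_l$, $Q_l=A_l:B_l$, and $\kappa=(n+1)^2$. We have $A_l\leqslant M_k$ for $k<l$, and $B_l\leqslant M_k$ for $k>l$. Thus $Q_l\leqslant M_k$ whenever $k\neq l$.

We claim that $Q_l\leqslant\kappa M_l$ for some $l$. Otherwise there are $v_1,\ldots,v_{n+1}\in\BR^n$ with $Q_l(v_l)=1$ and $M_l(v_l)<1/\kappa$. For $k\neq l$ the Cauchy--Schwarz inequality gives
\[
|v_k^{\mathsf T}Q_lv_l|\leqslant Q_l(v_k)^{1/2}\leqslant M_k(v_k)^{1/2}<\frac1{n+1}.
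\]
The matrix $(v_k^{\mathsf T}Q_lv_l)$ has diagonal entries $1$, so it is strictly diagonally dominant and has rank $n+1$. This is impossible since it factors through $\BR^n$.

Fix $l$ as in the claim and drop it from the notation. Let $v=v'+v''$ attain the minimum defining $Q(v)$. Since $E\leqslant A$ and $E'\leqslant B$, we have
\[
E'(v')\leqslant2E'(v)+2B(v''),\qquad E(v'')\leqslant2E(v)+2A(v').
\]
It follows that $(A+E'):(B+E)\leqslant3Q+2M\leqslant(3\kappa+2)M$. By \eqref{equ:current}, the exponential of the measure of the $l$th box is
\[
\frac{\det(A+E')\det(B+E)}{\det(A+B)\det M}=\frac{\det\big((A+E'):(B+E)\big)}{\det M}\cdot\frac{\det(A+B+M)}{\det(A+B)}.
\]
As $M\leqslant A+B$, this is at most $(3\kappa+2)^n2^n$.
\end{proof}

\section{Lemmas on $T$-paths and chord diagrams}
\label{sec:paths}

All friezes in this section are tropical. The link between Pitman operators and products of elementary matrices comes from \cite{BBO} and \cite{BK}; we prove the form which we need. See \cite{GS} for the related correspondence between tropical configurations and tensor invariants.

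\begin{Setup}[Walks]
For $H\in\fa$, let $\beta(H)\in U(\BT)$ be the element in which each letter $x_i$ has parameter $-\alpha_i(H)$. This does not depend on the reduced word, because tropical coordinate changes fix zero and commute with the action of $\fa$. We have $D(\beta(H))=-2H$. Using words which begin or end with $i$ gives
\begin{equation}
\label{equ:absorb}
x_i(r)\beta(H)=\beta(H)=\beta(H)x_i(r)\quad\text{if }r\leqslant-\alpha_i(H).
\end{equation}
In particular, $\beta(H)\beta(H)=\beta(H)$.

A \emph{walk} is a sequence $\pi=(\pi_0,\ldots,\pi_k)$ in $\fa$ whose steps are $0$ or $\pm e_r$. Define a frieze on $\{\infty,0,\ldots,k\}$, based at $\infty$, by
\[
u^\pi(q-1,q)=\beta(\pi_{q-1})\beta(\pi_q).
\]
Let $\xi^\pi$ be its restriction to $\{0,\ldots,k\}$. For $p<q$ set
\[
d^\pi(p,q)=D\big(u^\pi(p,q)\big)+\pi_p+\pi_q.
\]
Translating $\pi$ changes neither $\xi^\pi$ nor $d^\pi$. Equation \eqref{equ:C} remains true with $d^\pi$ in place of $D$.

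The \emph{Pitman operator} $\cE_i$ is defined by
\[
(\cE_i\pi)_q=\pi_q+m_q\alpha_i^\vee,\qquad m_q=\max_{p\leqslant q}\alpha_i(\pi_0-\pi_p).
\]
The non-zero steps of $\alpha_i(\pi)$ all have the same size. Hence $\cE_i$ reflects those steps at which $m_q$ increases, and $\cE_i\pi$ is again a walk.
\end{Setup}

\begin{Lemma}
\label{lem:Pitman}
\begin{enumerate}
\item If $\pi'=\cE_i\pi$, then $\xi^{\pi'}=\xi^\pi$ and $d^{\pi'}=d^\pi$.
\item If $\pi_0=0$ and each $\pi_q$ is dominant, then $d^\pi(0,q)=\pi_q$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i): By \eqref{equ:absorb} we can insert an extra letter and write
\[
u^\pi(q-1,q)=\beta(\pi_{q-1})\,x_i\big(-\alpha_i(\pi_q)\big)\,\beta(\pi_q).
\]
Lift each parameter $r$ to $e^{tr}$. Multiply the resulting real word on the left by $y_i(s)$, where $s=e^{t\alpha_i(\pi_0)}$.

Write $h(R)=e^{(\log R)\alpha_i^\vee}$. The matrix $y_i(s)$ commutes with $x_j(r)$ for $j\neq i$, and
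\[
y_i(s)x_i(r)=x_i\Big(\frac r{1+rs}\Big)h(1+rs)^{-1}y_i\Big(\frac s{1+rs}\Big).
\]
Move $y_i(s)$ to the right. For each initial segment $w$ of the word we get
\begin{equation}
\label{equ:push}
y_i(s)\,w=w'\,h(R)^{-1}y_i(s/R),
\end{equation}
where $R-1$ is $s$ times the sum of the parameters of the letters $x_i$ in $w$. The word $w'$ is obtained letter by letter. If $R_-$ and $R_+$ are the values of $R$ before and after a letter, then $x_i(r)$ becomes $x_i(r/(R_-R_+))$, and $x_j(r)$ becomes $x_j(rR_+^{-\alpha_j(\alpha_i^\vee)})$ for $j\neq i$.

In the $q$th factor, $t^{-1}\log R$ tends to $m_{q-1}$ before the extra letter and to $m_q$ after it. So the new factor tends to
\[
\beta(\pi'_{q-1})\,x_i(r')\,\beta(\pi'_q),\qquad r'=-\alpha_i(\pi_q)-m_{q-1}-m_q.
\]
If $m_q=m_{q-1}$, then $r'=-\alpha_i(\pi'_q)$. Otherwise $m_q=\alpha_i(\pi_0-\pi_q)$ and $m_{q-1}=\alpha_i(\pi_0-\pi_{q-1})$, which gives $r'=-\alpha_i(\pi'_{q-1})$. In both cases \eqref{equ:absorb} shows that the factor tends to $u^{\pi'}(q-1,q)$.

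By \eqref{equ:push} we have $y_i(s)wF_0=w'F_0$. So the two real tuples of flags indexed by $0,\ldots,k$ lie in the same orbit, and $\xi^{\pi'}=\xi^\pi$.

Upper right minors are unchanged by multiplying by $y_i$ on either side. Applying \eqref{equ:push} at $p$ and at $q$ therefore gives
\[
D\big(u^\pi(p,q)\big)=D\big(u^{\pi'}(p,q)\big)+(m_p+m_q)\alpha_i^\vee,
\]
which says that $d^{\pi'}=d^\pi$.

(ii): Equation \eqref{equ:absorb} gives $u^\pi(0,q)=\beta(0)$.
\end{proof}

\begin{Lemma}
\label{lem:Lipschitz}
Let $\pi,\pi'$ be walks of length $k$ whose coordinates differ by at most $1$ at each time. Let $P\subseteq\{0,\ldots,k\}$ be a subpolygon. The restrictions of $\xi^\pi$ and $\xi^{\pi'}$ to $P$ are at distance at most $L$, where $L$ depends only on $n$ and $|P|$.
\end{Lemma}

\begin{proof}
Corresponding letters have parameters which differ by at most $2$. Over $\BT$, the $T$-path formula \eqref{equ:Tpath} writes each minor as a maximum of sums of at most $n^2$ parameters. So the minors of $u^\pi(p,q)$ and $u^{\pi'}(p,q)$ differ by at most $2n^2$. Coordinates are Lipschitz functions of minors, and restriction from $P\cup\{\infty\}$ to $P$ is Lipschitz.
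\end{proof}

\begin{Setup}[Chord diagrams]
\label{set:chords}
A \emph{diagram} $\cD$ is a finite set of geodesics with pairwise different end points and no $(n+1)$-crossing. The end points cut the circle into \emph{gaps}.

For points $a,b$ in gaps, consider the geodesics of $\cD$ which separate $a$ from $b$. Define $\lambda(a,b)$ by letting $\lambda_1+\cdots+\lambda_j$ be the largest size of a union of $j$ non-crossing families of them. By Greene's theorem \cite{Gr}, this is a partition whose number of parts is the size of the largest crossing among them. Hence $\lambda(a,b)$ is a dominant element of $\fa$, and $\omega_n(\lambda(a,b))$ counts the geodesics separating $a$ from $b$.

We need the following two results.
\begin{itemize}
\item As $b$ runs once round the circle from $a$, visiting each gap, $\lambda(a,b)$ is a walk. It is the oscillating tableau attached to $\cD$ by Sundaram's bijection, in its growth diagram form \cite{Kr}.
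\item This bijection takes rotation of diagrams to promotion of oscillating tableaux \cite{PRW}. Explicitly, let $a'$ lie in the gap after that of $a$. Delete the first entry of the walk $\lambda(a,-)$, translate the rest to start at $0$, and apply Pitman operators until all entries are dominant. The result is the walk $\lambda(a',-)$, up to the gap of $a$.
\end{itemize}
In the language of \cite{PRW}, the operator $\cE_i$ applies the $i$th crystal raising operator as often as possible.
\end{Setup}

A geodesic \emph{separates} a finite set $P$ if its ends lie in different components of the complement of $P$.

\begin{Lemma}
\label{lem:diagram}
Each diagram $\cD$ determines a frieze $\xi_\cD$ on the union of its gaps. The construction commutes with orientation preserving homeomorphisms of the circle, and has the following properties for each polygon $P$ in this union.
\begin{enumerate}
\item $[a,b;c,d]_{\xi_\cD}$ is twice the number of geodesics of $\cD$ in $[a,b]\times[c,d]$.
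\item Deleting a geodesic which does not separate $P$ does not change $\xi_\cD|_P$.
\item Deleting any one geodesic moves $\xi_\cD|_P$ by at most $L$, where $L$ depends only on $n$ and $|P|$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Call distinct cyclically ordered points $a_0,\ldots,a_k$ in gaps a \emph{list} if there is at most one end point between $a_{q-1}$ and $a_q$ for $1\leqslant q\leqslant k$. No condition is imposed between $a_k$ and $a_0$. Give a list the frieze $\xi^\pi$, where $\pi_q=\lambda(a_0,a_q)$.

These friezes are compatible with three operations on lists. For deleting the last point, this is clear. For inserting a point between two others, it holds since $\beta(H)\beta(H)=\beta(H)$. For deleting the first point, it follows from Lemma \ref{lem:Pitman}(i) and Setup \ref{set:chords}, because Pitman operators commute with repeating an entry and with discarding a final segment.

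Deleting the first point also preserves $d^\pi$. Doing so $p$ times and using Lemma \ref{lem:Pitman}(ii) gives
\begin{equation}
\label{equ:d}
d^\pi(p,q)=\lambda(a_p,a_q).
\end{equation}

Define $\xi_\cD|_P$ by restriction from a list which contains $P$, begins at a vertex $a$ of $P$, and ends at the predecessor of $a$. Two such lists have a common refinement, so the result depends at most on $a$.

To see that it does not depend on $a$, prolong the list to a point $a_k$ just before $a_0=a$ and in the same gap. Then $\lambda(a_k,-)=\lambda(a_0,-)$, so \eqref{equ:C} and \eqref{equ:d} give $C(a_k,a_0;a_1,a_{k-1})=0$. By Lemma \ref{lem:move}, replacing $a_0$ by $a_k$ does not change the frieze on $P$. We can now delete the points before the successor of $a$ in $P$, and move $a_k$ to $a$ without changing the walk. This gives a list which begins at the successor, as required.

Thus $\xi_\cD$ is well defined and compatible with restriction. It commutes with homeomorphisms because only the cyclic order was used.

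For (i), apply $\omega_n$ to \eqref{equ:C} and use \eqref{equ:d}. A geodesic contributes $2$ if it lies in the box and $0$ otherwise. For (ii), choose the list to omit the component which contains both ends of the geodesic. The walk is then unaffected by the deletion.

For (iii), use the same list for both diagrams. Each sum $\lambda_1+\cdots+\lambda_j$ drops by $0$ or $1$, so each part changes by at most $1$. Now apply Lemma \ref{lem:Lipschitz}.
\end{proof}

We pass from diagrams to measures by sampling. Fix a non-principal ultrafilter on the natural numbers. Call $(\nu,P)$ \emph{admissible} if $\nu$ is a finite measure on geodesics whose support has no $(n+1)$-crossing, and $P\subset\partial\Gamma$ is a polygon such that the geodesics with an end in $P$ form a $\nu$-null set.

\begin{Lemma}
\label{lem:measure}
Each admissible pair determines a frieze $\xi_{\nu,P}$ on $P$. The construction commutes with orientation preserving homeomorphisms, and:
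\begin{enumerate}
\item $[a,b;c,d]_{\xi_{\nu,P}}=2\nu([a,b]\times[c,d])$.
\item Let $(\nu',P')$ be admissible with $P'\subseteq P$, and suppose that $\nu$ and $\nu'$ agree on the geodesics which separate $P'$. Then $\xi_{\nu,P}|_{P'}=\xi_{\nu',P'}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Take a Poisson process of geodesics with intensity $N\nu$. Almost surely it has no $(n+1)$-crossing and no end point in $P$. Pull coinciding end points slightly apart, in the order which creates no new crossings. This gives a random diagram $\cD_N$, well defined up to a homeomorphism fixing $P$.

Let $Y_N$ be the coordinate vector of $\xi_{\cD_N}|_P$, divided by $N$. The empty diagram has coordinate vector zero, so Lemma \ref{lem:diagram}(iii) bounds the mean of $Y_N$ by $L|\nu|$, where $|\nu|$ is the total mass.

The Poincar\'e inequality for Poisson processes \cite[thm.\ 18.7]{LP} says that if adding one point changes a function by at most $\delta$, then its variance is at most $\delta^2$ times the total intensity. So each coordinate of $Y_N$ has variance at most $L^2|\nu|/N$.

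Define $\xi_{\nu,P}$ as the limit of the means along the ultrafilter. Then $Y_N$ converges to it in probability along the ultrafilter. Coordinate changes, restrictions, and cross-ratios are continuous and positively homogeneous, so they commute with this limit. In particular, the definition is independent of coordinates and commutes with homeomorphisms.

Part (i) follows from Lemma \ref{lem:diagram}(i) and the law of large numbers. For (ii), the geodesics which separate $P'$ have the same law in the two processes, and Lemma \ref{lem:diagram}(ii) allows us to discard all others.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}
\label{sec:A}

\begin{proof}[Proof of Theorem \ref{thm:A}]
(i) $\Rightarrow$ (ii): Hitchin representations are maximal.

(ii) $\Rightarrow$ (iii): Let $\varepsilon_m\mu_{\rho_m}\to\mu$ with $\varepsilon_m\to0$, and suppose that the support of $\mu$ contains an $(n+1)$-crossing. Choose points as in Theorem \ref{thm:C} such that the $l$th geodesic is interior to the $l$th box. The interior of each box has positive $\mu$-measure, so its $\mu_{\rho_m}$-measure tends to infinity. This contradicts Theorem \ref{thm:C}.

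(iii) $\Rightarrow$ (i): Let $Z$ be the set of points $a\in\partial\Gamma$ with trivial stabiliser such that the geodesics ending at $a$ form a $\mu$-null set. The set $Z$ is invariant, and it is dense because its complement is countable. We will construct an invariant tropical frieze on $Z$.

Let $P\subset Z$ be a polygon. A \emph{truncation} of $P$ is a family $I$ of pairwise disjoint open intervals $I(a)\ni a$, for $a\in P$. Let $\nu$ be the restriction of $\mu/2$ to the geodesics which separate $P$ and do not have both ends in any one $I(a)$. These geodesics form a relatively compact set, so $(\nu,P)$ is admissible. Write $\xi(P,I)=\xi_{\nu,P}$.

An interval $I(a)$ contains only one vertex of $P$. Hence Lemma \ref{lem:measure} gives
\begin{equation}
\label{equ:truncated}
[a,b;c,d]_{\xi(P,I)}=\mu\big([a,b]\times[c,d]\big),\qquad \xi(P,I)|_{P'}=\xi(P',I|_{P'})
\end{equation}
for each box with corners in $P$ and each subpolygon $P'$.

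For each $a\in Z$ choose open intervals $I_1(a)\supseteq I_2(a)\supseteq\cdots$ which shrink to $a$. Stabilisers are trivial, so we can arrange that $I_k(\gamma a)=\gamma I_k(a)$ for all $\gamma\in\Gamma$. For a fixed polygon $P$, these intervals form a truncation when $k$ is large. We claim that the friezes $\xi(P,I_k)$ are bounded.

For each $a\in P$ choose points $a_-,a_+\in Z$ just before and after $a$, so that the intervals $[a_-,a_+]$ are pairwise disjoint. Let $Q$ be the set of these new points. Fix a truncation of $Q$ by intervals whose closures avoid $P$. For large $k$ it combines with $I_k$ to give a truncation of $P\cup Q$, and hence a frieze $\xi_k$ on $P\cup Q$. By \eqref{equ:truncated}, $\xi_k|_P=\xi(P,I_k)$, while $\xi_k|_Q$ is independent of $k$.

Replace the vertices $a\in P$ by $a_+$, one at a time. Let $b$ and $b'$ be the successor and predecessor of $a$ in $P$. By Lemma \ref{lem:move} and monotonicity, replacing $a$ moves the restriction of $\xi_k$ by at most
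\[
L\,m\big([a_-,a_+]\times[b_-,b'_+]\big).
\]
This bound depends only on $\xi_k|_Q$, and so does the frieze obtained after all the replacements. The claim follows.

Define $\xi|_P$ as the limit of $\xi(P,I_k)$ along the ultrafilter. By \eqref{equ:truncated}, these limits form a tropical frieze $\xi$ on $Z$ whose cross-ratios are the $\mu$-measures of boxes. It is $\Gamma$-invariant because $\mu$ is invariant, the intervals $I_k(a)$ are equivariant, and the construction of Lemma \ref{lem:measure} commutes with homeomorphisms.

Theorem \ref{thm:B} now gives Hitchin representations $\rho_t$ with $t^{-1}\mu_{\rho_t}\to\mu$.
\end{proof}

\end{document}
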